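\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,latexsym}
\newtheorem{thm}{\indent Theorem}[section]
\newtheorem{lem}[thm]{\indent Lemma}
\newtheorem{prop}[thm]{\indent Proposition}
\newtheorem{cor}[thm]{\indent Corollary}
\newtheorem*{problem}{\indent Problem}
\theoremstyle{definition}
\newtheorem{rmk}{\indent Remark}[section]
\newcommand{\bbr}{{\mathbb R}}
\newcommand{\bbh}{{\mathbb H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vfi}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{Area}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\numberwithin{equation}{section}

\begin{document}

\title[A hemisphere theorem for elliptic Weingarten surfaces]
{A hemisphere theorem for complete elliptic Weingarten surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete immersed surfaces in $\bbr^3$ that satisfy an elliptic Weingarten equation
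\[
H=g(H^2-K),\qquad 4t\,g'(t)^2<1.
\]
We prove that such a surface is a plane or a circular cylinder whenever its Gauss image lies in a closed hemisphere. No uniform ellipticity, curvature bound or embeddedness is assumed. This answers a question of Sa Earp and Toubiana, known as the Bernstein problem for Weingarten multigraphs. For every equation that is satisfied by a circular cylinder, we also bound the intrinsic radius of multigraphs. An example shows that such a bound can fail when $g(0)\ne0$ and no cylinder satisfies the equation.
\end{abstract}

\maketitle

\section{Introduction}

How small the Gauss image of a complete surface can be is a classical question of global surface theory; see \cite{HOS,Os,Si}. Here we consider it for elliptic Weingarten surfaces, the fully nonlinear counterparts of surfaces of constant mean curvature. Let $\Sigma$ be a connected oriented $C^2$ surface without boundary, immersed in $\bbr^3$. We write $N$ for its unit normal, $A=-dN$ for its shape operator, $k_1\ge k_2$ for its principal curvatures, and $H$, $K$ for its mean and Gaussian curvatures. It is an \emph{elliptic Weingarten surface} if
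\be\label{W}
H=g(H^2-K),\qquad g\in C^1([0,\infty)),\qquad 4t\,g'(t)^2<1\quad(t\ge0).
\ee
A surface is a \emph{multigraph} if its Gauss image lies in an open hemisphere. A multigraph need not be a graph, and it need not be embedded or proper.

Constant functions $g$ give minimal and constant mean curvature surfaces, and $g(t)=\sqrt{1+t}$ gives $K=1$. The equation is \emph{of minimal type} if $g(0)=0$, and \emph{uniformly elliptic} if $\sup_t4t\,g'(t)^2<1$. For the global theory of (\ref{W}) we refer to Rosenberg and Sa Earp \cite{RS} and to Sa Earp and Toubiana \cite{ST2,ST}.

Hoffman, Osserman and Schoen \cite{HOS} proved that a complete surface of constant mean curvature with Gauss image in a closed hemisphere is a plane or a circular cylinder. Simon \cite{Si} proved that an entire graph with quasiconformal Gauss map is a plane, which covers entire solutions of uniformly elliptic equations of minimal type. Adapting a continuation argument of Hauswirth, Rosenberg and Spruck \cite{HRS}, Fern\'andez, G\'alvez and Mira extended the theorem of \cite{HOS} as follows; see Theorems B, C and D in \cite{FGM}.

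\begin{thm}[\cite{FGM}]\label{T0}
Let $\Sigma$ be a complete solution of (\ref{W}), with $g\in C^2$, whose Gauss image lies in a closed hemisphere. Then $\Sigma$ is a plane or a circular cylinder in each of the following cases:
\begin{enumerate}
\item the second fundamental form of $\Sigma$ is bounded;
\item the equation is uniformly elliptic;
\item $g(0)=0$, and one of the two functions $g(t)\pm\sqrt t$ is bounded.
\end{enumerate}
\end{thm}

Barbieri, G\'alvez, Lian and Zhang \cite[Section 7]{BGLZ} recently carried some of these results over to relations that are not symmetric in the principal curvatures. Theorem \ref{T0} says nothing about surfaces of unbounded curvature when, for example,
\[
g(t)=(1+t)^{1/2}-(1+t)^{1/4}+b,\qquad b\in\bbr .
\]
The general question goes back to Sa Earp and Toubiana \cite[Question 2, p.~699]{ST}. In \cite{FGM} it is called the \emph{Bernstein problem for multigraphs}. It contains the corresponding question for entire graphs, and unlike that question it is nontrivial also when $g(0)\ne0$.

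\begin{problem}[\cite{FGM,ST}]
Let $\Sigma$ be a complete elliptic Weingarten surface in $\bbr^3$ whose Gauss image lies in a closed hemisphere. Must $\Sigma$ be a plane or a cylinder?
\end{problem}

Our solution starts from an idea of Sun, Xing and Xu \cite{SXX} in affine geometry. They map an affine maximal type surface into the hyperbolic plane $\bbh^2$ and pull back the bounded primitive $dX/Y$ of the area form to estimate its curvature. Suppose that $N_3>0$ and that the equation allows the principal curvatures $(\kappa,0)$. We use the map
\be\label{Zintro}
Z=X+iY:\Sigma\longrightarrow\bbh^2,\qquad X=N_1+\kappa x_1,\quad Y=\arg(N_2+iN_3).
\ee
Its Jacobian has a sign and controls its differential, but $Z$ may be far from quasiconformal where the curvature is large. We therefore truncate the primitive along the graph of the test function. In \cite{SXX} the resulting estimate is fed into a spectral theorem of Castillon. Our constants depend on $g$, so that theorem is not available, and we deduce instead a Harnack inequality for $N_3$ which requires no curvature estimate.

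\begin{thm}\label{T1}
Let $\Sigma$ be a complete elliptic Weingarten surface in $\bbr^3$ whose Gauss image lies in a closed hemisphere. Then $\Sigma$ is a plane or covers a circular cylinder.
\end{thm}

Apart from a case in which all solutions are locally convex, the equation enters the proof only through the inequalities
\be\label{I}
D:=(\kappa-k_1)k_2\ge0,\qquad |k_1+k_2-\kappa|\le\Lambda\bigl(\sqrt D+D\bigr),
\ee
where $\kappa\ge0$ and $\Lambda\ge1$ are constants. The term linear in $D$ accounts for the loss of uniform ellipticity. Denote by $B_r(p)$ the open intrinsic ball of $\Sigma$ with center $p$ and radius $r$.

\begin{thm}\label{T2}
Let $\Sigma$ be a multigraph satisfying (\ref{I}).
\begin{enumerate}
\item If $\kappa=0$ and $\Sigma$ is complete, then $\Sigma$ is a plane.
\item If $\kappa>0$ and $B_R(o)$ is relatively compact in $\Sigma$, then $R\le R_*$, where $R_*$ depends only on $\kappa$ and $\Lambda$. In particular, $\Sigma$ is not complete.
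\end{enumerate}
\end{thm}

Part (2) applies to every equation (\ref{W}) that is satisfied by a circular cylinder. Remark \ref{R} shows that the weaker assumption $g(0)\ne0$ is not enough for such a radius estimate.

Section 2 derives (\ref{I}) and collects the pointwise properties of $Z$. Section 3 contains the integral estimates and the Harnack inequality. Theorems \ref{T2} and \ref{T1} are proved in Section 4.

\section{Preliminaries}

This section relates (\ref{W}) to (\ref{I}), computes the differential of $Z$, and states two classical theorems. Gradients $\nabla$, norms and the area element $d\Sigma$ refer to the induced metric.

\vskip0.1in
\noindent{\textbf{2.1. The Weingarten equation}}

Reversing the orientation replaces $g$ by $-g$, so we may assume $g(0)\ge0$. Put $k_\pm(\sigma):=g(\sigma^2)\pm\sigma$ for $\sigma\ge0$. A solution of (\ref{W}) has $k_1=k_+(\sigma)$ and $k_2=k_-(\sigma)$ with $\sigma=\frac12(k_1-k_2)$. Ellipticity means that $k_+'>0>k_-'$.

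\begin{lem}\label{Lalt}
If $g(0)\ge0$, then one of the following holds.
\begin{enumerate}
\item There are $\kappa\ge0$ and $\Lambda\ge1$ such that every solution of (\ref{W}) satisfies (\ref{I}).
\item Every solution of (\ref{W}) has $k_2>0$, and for each $M>0$ there is $c_M>0$ such that $K\ge c_M$ wherever $k_1\le M$.
\end{enumerate}
\end{lem}

\textbf{Proof.} Suppose that $k_-(\sigma_0)=0$ for some $\sigma_0\ge0$, and put $\kappa=k_+(\sigma_0)=2\sigma_0$. By monotonicity, $D=uv$ with $u=|k_+-\kappa|$ and $v=|k_-|$. On $[0,\sigma_0+1]$ both $u$ and $v$ are comparable to $|\sigma-\sigma_0|$, so $u+v\le C\sqrt D$. On $[\sigma_0+1,\infty)$ both have a positive lower bound, so $u+v\le CD$. This gives (1). Otherwise $k_->0$ everywhere. Then $k_1\le M$ implies $\sigma\le M/2$ and $K\ge k_-(M/2)^2$, which gives (2). \hfill$\Box$

\vskip0.1in
\noindent{\textbf{2.2. The map $Z$ and related identities}}

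From here to the end of Section 4.1, $\Sigma$ satisfies (\ref{I}). After a dilation, which changes $\Lambda$, we assume that $\kappa\in\{0,1\}$. The letters $C,c,\ep$, with or without indices, denote positive constants that depend only on $\Lambda$ unless another dependence is indicated. Let $x=(x_1,x_2,x_3)$ be the position vector, and set
\[
\nu:=N_3,\qquad \Phi:=N+\kappa(x_1,x_2,0).
\]
The quantities $\nu$ and $|\Phi(q)-\Phi(q')|$ are unchanged by translations and by rotations about the $x_3$-axis. Note that $|\nu(q)-\nu(q')|\le|\Phi(q)-\Phi(q')|$.

Where $a:=\sqrt{1-N_1^2}$ is positive, write $(N_2,N_3)=a(\cos Y,\sin Y)$ and define $X$ and $Z$ by (\ref{Zintro}). The vector fields
\[
\tau:=a^{-1}\nabla x_1,\qquad \xi:=(0,-\sin Y,\cos Y)
\]
form an orthonormal tangent frame, which we take to be positively oriented when integrating forms. Then
\be\label{proj}
dx_1\wedge dx_3=N_2\,d\Sigma,\qquad dx_1\wedge dx_2=-\nu\,d\Sigma.
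\ee
If $\nu>0$, these objects are globally defined, with $0<Y<\pi$ and $\sin Y\ge\nu$.

\begin{lem}\label{LZ}
Let $S:=A-\kappa\,\tau\otimes\tau$ and $J:=-\det S$. Then
\be\label{dZ}
\nabla X=-aS\tau,\qquad \nabla Y=-a^{-1}S\xi,\qquad dY\wedge dX=J\,d\Sigma.
\ee
Moreover, with $C_0:=\Lambda+2$,
\be\label{SJ}
J\ge0,\qquad |S|\le C_0\bigl(\sqrt J+J\bigr).
\ee
\end{lem}

\textbf{Proof.} We have $\nabla X=(\kappa-A)\nabla x_1$ and
\[
dY=a^{-2}(N_2\,dN_3-N_3\,dN_2)=a^{-1}\langle dN,\xi\rangle .
\]
Since $S\xi=A\xi$, this gives (\ref{dZ}). Next,
\[
J=-k_1k_2+\kappa\langle A\xi,\xi\rangle\ge-k_1k_2+\kappa k_2=D\ge0 .
\]
As $|S|^2=(k_1+k_2-\kappa)^2+2J$, (\ref{SJ}) follows from (\ref{I}). \hfill$\Box$

The map $Z$ depends on the horizontal axes. When $\kappa=1$, its Jacobian with respect to the hyperbolic metric cannot be small for all choices of axes at once.

\begin{lem}\label{Lsix}
Let $\kappa=1$ and $\nu>0$. For $j\in\mathbb Z/6\mathbb Z$, define $Y_j,\tau_j,S_j,J_j$ using the coordinates rotated by $j\pi/3$ about the $x_3$-axis. Then $\sum_jJ_j/Y_j^2\ge c$ on $\Sigma$.
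\end{lem}

\textbf{Proof.} At a given point there are two consecutive indices, say $0$ and $1$, for which the second component of $N$ is at least $\frac12\sqrt{1-\nu^2}$. For these indices $Y_j\le2\arcsin\nu\le\pi\nu$. By (\ref{proj}) and $a\le1$,
\[
|S_0|+|S_1|\ge|\tau_0\otimes\tau_0-\tau_1\otimes\tau_1|\ge|\tau_0\wedge\tau_1|\ge\nu\sin\tfrac\pi3 .
\]
Since $\nu\le1$, (\ref{SJ}) now gives $J_0+J_1\ge c\nu^2$. \hfill$\Box$

Let $\nu>0$ on $\Sigma$ and $\nu(p)<1$. We call the coordinates \emph{adapted to $p$} if $x(p)=0$, $N_1(p)=0$ and $N_2(p)>0$. Then $X(p)=0$ and $Y(p)\le2\nu(p)$. Where $\kappa|x_1|<1$, put
\[
s:=x_1,\qquad y:=x_2-\frac{\kappa x_1^2}{1+\sqrt{1-\kappa^2x_1^2}},\qquad z:=x_3 .
\]
The level sets of $y$ in $\bbr^3$ are vertical planes or half-cylinders. Where $N_2>0$, we use $(s,z)$ as local coordinates on $\Sigma$. Subscripts $s,z$ denote derivatives in these coordinates, and $\partial u=(u_s,u_z)$.

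\begin{lem}\label{Lloc}
Suppose that $\kappa|s|\le\frac1{10}$ and $|Z|\le\frac1{10}$ at a point. There $|N_1|\le\frac15$, $N_2\ge\frac9{10}$, $\nu\le Y\le2\nu$, and $|\nabla u|\le|\partial u|\le2|\nabla u|$ for every function $u$. Furthermore,
\begin{gather}
|\partial y|\le2|Z|,\qquad |y_z|\le2Y,\qquad |y_{ss}|\le C(\kappa|Z|+|\partial Z|),\label{loc1}\\
|X_z-a^3Y_s|\le CY|\partial Z|,\qquad |\partial a|\le C(\kappa+|\partial Z|),\label{loc2}\\
|\Phi-(0,1,0)|\le C|Z|+\kappa|y|.\label{loc3}
\end{gather}
\end{lem}

\textbf{Proof.} The first assertions and the bound on $\partial a$ follow from $N_1=X-\kappa s$. Put $\Gamma(t)=t/\sqrt{1-t^2}$. From $\langle N,dx\rangle=0$ we get
\[
-y_s=\frac{\Gamma(X-\kappa s)}{\cos Y}+\Gamma(\kappa s),\qquad -y_z=\tan Y.
\]
The right-hand sides are smooth functions of $(\kappa s,X,Y)$ that vanish for $Z=0$. Estimating their derivatives gives (\ref{loc1}). The identity $y_{sz}=y_{zs}$ reads
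\[
X_z=\frac{a^3}{\cos Y}\bigl(Y_s-\Gamma(N_1)\sin Y\;Y_z\bigr),
\]
which gives (\ref{loc2}). Finally $\Phi_1=X$, $\Phi_3=\nu$ and
\[
\Phi_2-1=\sqrt{1-(X-\kappa s)^2}\,\cos Y-\sqrt{1-\kappa^2s^2}+\kappa y .
\]
This proves (\ref{loc3}). \hfill$\Box$

\vskip0.1in
\noindent{\textbf{2.3. Two classical theorems}}

The first is the open mapping theorem for quasiregular maps; see Section 5.5 of \cite{AIM}.

\begin{thm}\label{Topen}
Let $F$ be a $C^1$ map from a planar domain to $\bbr^2$ with $|DF|^2\le Q\det DF$ for some constant $Q$. Then $F$ is constant or open.
\end{thm}

The second is the Hadamard--Stoker theorem, in the low regularity form due to van Heijenoort.

\begin{thm}[\cite{vH}]\label{THS}
A complete connected immersed $C^2$ surface in $\bbr^3$ with $K>0$ is embedded as the boundary of a convex set with nonempty interior.
\end{thm}

Theorem \ref{Topen} reduces closed hemispheres to open ones. For solutions of (\ref{W}) this is Lemma A of \cite{FGM}.

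\begin{lem}\label{Lclosed}
If $\nu\ge0$, then either $\nu>0$ everywhere, or $\Sigma$ is immersed into a plane or a circular cylinder.
\end{lem}

\textbf{Proof.} Let $\nu(p)=0$ and rotate about the $x_3$-axis so that $N(p)=(0,1,0)$. Near $p$ we may take $Y\ge0$ with $Y(p)=0$. As $J$ is locally bounded, Lemma \ref{LZ} shows that Theorem \ref{Topen} applies near $p$ to $(Y,X)$ as a function of $(x_1,x_3)$. This map is not open, so it is constant, and $\nu=0$, $S=0$ near $p$. Hence $\nu\equiv0$, and $A$ is everywhere $\kappa$ times the projection onto the horizontal tangent line. Thus $\Phi$ is constant. If $\kappa=0$, then $N$ is constant. If $\kappa=1$, then $|(x_1,x_2,0)-\Phi|=1$. \hfill$\Box$

\section{A Harnack inequality for multigraphs}

In this section $\nu>0$, and $\Sigma$ need not be complete. A ball $B_r(p)$ is called \emph{admissible} if it is relatively compact in $\Sigma$ and $\kappa r\le\frac1{10}$. We first show that an area bound on the set where $Z$ is small controls the oscillation of $\Phi$. We then obtain such area bounds from a lower bound on $\nu$, and finally remove the lower bound by a summation argument.

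\vskip0.1in
\noindent{\textbf{3.1. The truncated primitive and integral estimates}}

We use Stokes' formula in the form $\int dF\wedge du=0$, where $F$ is Lipschitz with compact support and $u$ is $C^1$. It follows from the smooth case by approximation. The next lemma is our counterpart of Lemma 3.2 in \cite{SXX}.

\begin{lem}\label{Lenergy}
Let $V\subset\Sigma$ be open and relatively compact. Let $\zeta$ be locally Lipschitz near $\overline V$, with $\zeta>Y$ in $V$ and $\zeta=Y$ on $\partial V$. Suppose that $|d\zeta\wedge dX|\le\psi|\nabla X|$ almost everywhere in $V$, where $\psi$ is measurable and $0\le\psi\le\ep_0:=1/(4C_0)$. Then
\be\label{energy}
E:=\int_V\frac{\zeta^2J}{Y^2}\,d\Sigma\le16C_0^2\int_V\psi^2\,d\Sigma .
\ee
\end{lem}

\textbf{Proof.} The function $F=\zeta^2/Y-\zeta$ vanishes on $\partial V$. Extend it by zero. Stokes' formula for $dF\wedge dX$ and Lemma \ref{LZ} give
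\[
E=\int_V\Bigl(\frac{2\zeta}Y-1\Bigr)d\zeta\wedge dX
\le2C_0\int_V\frac\zeta Y\,\psi\bigl(\sqrt J+J\bigr)d\Sigma .
\]
In $V$ we have $\zeta/Y\le\zeta^2/Y^2$. Hence $E\le2C_0\sqrt E\,\|\psi\|_{L^2(V)}+\frac12E$, which is (\ref{energy}). \hfill$\Box$

\begin{cor}\label{Cgap}
Let $\eta:\Sigma\to[0,1]$ be Lipschitz with compact support and $|\nabla\eta|\le\ep_0/2\pi$. Then
\be\label{gap}
\int_{\{\eta=1\}}(J+\kappa)\,d\Sigma\le C\int_\Sigma|\nabla\eta|^2\,d\Sigma .
\ee
\end{cor}

\textbf{Proof.} Take $\zeta=2\pi\eta$, $V=\{Y<\zeta\}$ and $\psi=|\nabla\zeta|$. Since $Y<\pi$, the set $V$ contains $\{\eta=1\}$, and (\ref{energy}) bounds the integrals of $J/Y^2$ and of $J$ over that set. If $\kappa=1$, add the bounds for the six systems of coordinates in Lemma \ref{Lsix}. \hfill$\Box$

Let $B_r(p)$ be admissible, and use coordinates adapted to $p$. For $0<\rho\le r$ and $2\nu(p)<\mu\le\frac1{10}$, let $U(r,\rho,\mu)$ be the component containing $p$ of
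\[
\{q\in B_r(p):\ |s|<\rho,\ |y|<\mu\rho,\ |Z|<\mu\}.
\]
Lemma \ref{Lloc} applies on this set. Put $\ep_1:=\ep_0/2<\frac1{10}$.

\begin{lem}\label{Losc}
For every $M\ge1$ there is $T(M)\ge4$, depending only on $M$ and $\Lambda$, with the following property. Let $U=U(r,\rho,\mu)$, and suppose that
\[
T(M)\,\nu(p)\le\mu\le\ep_1\min\{\rho,1\},\qquad \area\bigl(U\cap\{|z|<\rho\}\bigr)\le M\rho^2 .
\]
Then $|\Phi-\Phi(p)|\le T(M)\,\nu(p)$ on $B_{\rho/8}(p)$.
\end{lem}

\textbf{Proof.} On $U$ define
\[
\vfi:=\max\Bigl\{\frac{\dist(p,\cdot)}r,\frac{|s|}\rho,\frac{|y|}{\mu\rho},\frac{|z|}\rho\Bigr\},
\qquad \zeta:=\mu(1-\vfi)-|X|,\qquad h:=\log|Z| .
\]
By (\ref{loc1}), $|\nabla\vfi|\le2/\rho$. For $t<1$ and $\mu'<\mu$, the set $\{q\in U:\vfi\le t,\ |Z|\le\mu'\}$ is compact.

Let $V=\{q\in U:Y<\zeta\}$. On its closure $|X|+Y+\mu\vfi\le\mu$. Since $Y>0$, and $\vfi>0$ away from $p$, this closure is a compact subset of $U$. As $d|X|\wedge dX=0$ almost everywhere, Lemma \ref{Lenergy} applies with $\psi=2\mu/\rho$ and gives $E\le CM\mu^2$. The set $W=\{q\in U:\vfi<\frac12,\ |Z|<\frac\mu8\}$ lies in $V$, and $\zeta>\frac38\mu$ on it. Therefore $\int_WJY^{-2}d\Sigma\le CM$. By Lemma \ref{LZ} and the Cauchy--Schwarz inequality,
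\be\label{L1}
\int_W|\nabla h|\,d\Sigma\le C\int_W\Bigl(\frac{\sqrt J}Y+\mu\frac J{Y^2}\Bigr)d\Sigma\le CM\rho .
\ee

We now argue as in the Courant--Lebesgue lemma. By (\ref{L1}) and the coarea formula, there is $t\in(\frac14,\frac12)$ such that $W\cap\{\vfi=t\}$ has finite length and the integral of $|\nabla h|$ over it is at most $M':=CM$. The image of this set under $h$ thus has measure at most $M'$. We require $T(M)\ge20e^{M'+1}$, so that
\[
h(p)+M'+1<\log(\mu/8).
\]
The set $\{q\in U:\vfi=t,\ |Z|\le\mu/8\}$ is compact. Consequently some nonempty open interval $I\subset(h(p),h(p)+M'+1)$ contains no value of $h$ on $U\cap\{\vfi=t\}$.

Choose $\chi\in C_0^\infty(I)$ with $\chi\ge0$ and $\chi\not\equiv0$, and let $\theta=\arg Z\in(0,\pi)$. The function $\theta\chi(h)$ has compact support in $U_t:=U\cap\{\vfi<t\}$. Hence
\[
0=\int_{U_t}d\bigl(\theta\chi(h)\bigr)\wedge dh=\int_{U_t}\chi(h)\frac J{|Z|^2}\,d\Sigma .
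\]
By Lemma \ref{LZ}, $\chi(h)\nabla h=0$ on $U_t$. The function $\int_{-\infty}^h\chi$ is therefore locally constant on $U_t$, and it vanishes at $p$. On the component of $U_t$ containing $p$ we conclude that
\be\label{Zbound}
|Z|\le e^{M'+1}Y(p)<\mu/8 .
\ee
Along a path of length less than $\rho/8$ from $p$, both $\vfi<\frac14$ and (\ref{Zbound}) hold as long as the path stays in $U$. So the path never leaves $U$. Thus (\ref{Zbound}) holds on $B_{\rho/8}(p)$, and there $|y|\le\rho\, e^{M'+1}Y(p)$ by (\ref{loc1}). The conclusion follows from (\ref{loc3}) once $T(M)$ is large enough. \hfill$\Box$

\vskip0.1in
\noindent{\textbf{3.2. Area estimates}}

We call the integral curves of $\xi$ \emph{sections}. They are the lifts to $\Sigma$ of the lines parallel to the $x_2$-axis, and
\be\label{sec}
\xi(s)=0,\qquad \xi(y)=-\sin Y\le-\nu,\qquad \xi(z)=\cos Y .
\ee
The following observation takes the place of a global graph assumption.

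\begin{lem}\label{Lsweep}
Let $\mathcal G\subset\Sigma$ be open, and let $v\in C^1(\mathcal G)$ satisfy $\xi(v)\ne0$ everywhere. Let $U\subset\mathcal G$ be connected, and suppose that each point of $U$ is joined to $\{v=0\}$ by an arc of a section in $\mathcal G$. Then any two points of $U$ with the same value of $s$ are joined by an arc of a section in $\mathcal G$.
\end{lem}

\textbf{Proof.} The point $P(q)\in\{v=0\}$ reached from $q$ is unique, and by transversality it depends continuously on $q$. Thus $P(U)$ lies in one component of the $C^1$ curve $\{v=0\}$. On that component $s$ has no critical point, so it is injective. Hence $s(q)=s(q')$ implies $P(q)=P(q')$. \hfill$\Box$

In the next proof we estimate first the total curvature and then the area in terms of the area of the horizontal projection. This scheme comes from Simon's work on graphs \cite{Si}; see also \cite[Chapter 16]{GT}. Here it has to be localized in $Z$ as well as in space.

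\begin{lem}\label{Lsmall}
There are constants $\ep_2,c_1,C_1$ with the following property. Let $\nu\ge m>0$ on an admissible ball $B_r(p)$, and put $r_p:=mr/\nu(p)$. If $\nu(p)\le\ep_2\min\{r_p,1\}$, then
\[
|\Phi-\Phi(p)|\le C_1\nu(p)\qquad\hbox{on }B_{c_1r_p}(p).
\]
\end{lem}

\textbf{Proof.} Let $\mu$ and $\rho$ satisfy
\be\label{par}
\mu\ge40\,\nu(p),\qquad \mu\rho=\tfrac12mr,\qquad \mu\le\ep\min\{\rho,1\},
\ee
where $\ep\le\ep_1$ will be fixed below. In particular $\rho\le r/2$. Put $U=U(r/2,\rho,\mu)$. By (\ref{sec}), the section through a point of $U$ reaches $\{y=0\}$ within length $r/2$, hence inside $B_r(p)$. Lemma \ref{Lsweep} with $v=y$ shows that $(s,y)$ is injective on $U$. By (\ref{proj}),
\be\label{flat}
\int_U\nu\,d\Sigma\le4\mu\rho^2 .
\ee

In the following computation only, we write $s,z,y,X,Y$ for $s/\rho$, $z/\rho$, $y/(\mu\rho)$, $X/\mu$, $Y/\mu$. Derivatives refer to the rescaled coordinates, and integrals are taken over $U$ with respect to $ds\wedge dz$. Put
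\[
\lambda:=\tfrac2r\dist(p,\cdot),\qquad \mathcal J:=Y_sX_z-Y_zX_s\ge0 .
\]
Then $\lambda,|s|,|y|,|Z|<1$ on $U$, and $|\partial\lambda|\le4\rho/r=2m/\mu\le2Y$. Lemmas \ref{LZ} and \ref{Lloc} and (\ref{flat}) give
\begin{gather}
\int Y\le8,\qquad |\partial Z|\le C\bigl(\sqrt{\mathcal J}+\ep\mathcal J\bigr),\label{r1}\\
|y_s|\le2,\qquad |y_z|+|\partial\lambda|\le4Y,\qquad |y_{ss}|+|\partial a|\le C(1+|\partial Z|),\label{r2}
\end{gather}
and also $|X_z-a^3Y_s|\le CY|\partial Z|$. If $G$ is Lipschitz with compact support in $U$, the last inequality and an integration by parts in $s$ yield
\be\label{ibp}
\Bigl|\int GX_z\Bigr|\le C\int Y\bigl(|G_s|+|G|(1+|\partial Z|)\bigr).
\ee

We first bound the integral of $\mathcal J$. The function
\[
f:=(1-\lambda-s^2-y^2-X^2-Y)_+
\]
has compact support in $U$, because $Y>0$ everywhere and $\lambda>0$ away from $p$. From $\int f\,df\wedge dX=0$ and (\ref{r2}) we get
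\[
\int f\mathcal J\le\Bigl|\int f\beta X_z\Bigr|+C\int fY|\partial Z|,\qquad \beta:=2s+2yy_s .
\]
Let $w=\min\{f,Y\}$, so that $f=(f-Y)_++w$ and $fY\le w$. We apply (\ref{ibp}) to $G=(f-Y)_+\beta$. We have $|G|+|G_s|\le C(1+|\partial Z|)$, and $Y=w$ on the support of $G$. Using (\ref{r1}) and $w\le\sqrt{fY}$, we obtain
\[
\int f\mathcal J\le C\int w(1+|\partial Z|)\le C\int\bigl(Y+\sqrt Y\sqrt{f\mathcal J}+\ep f\mathcal J\bigr).
\]
Fix $\ep$ so small that the last term can be absorbed on the left. Then $\int f\mathcal J\le C$.

Next we bound the area. Let
\[
f_1:=\bigl(\tfrac14-\lambda-s^2-y^2-X^2-Y^2\bigr)_+,\qquad \hat z:=\max\{-1,\min\{z,1\}\}.
\]
Where $f_1>0$ we have $f\ge\frac14$. Therefore
\be\label{r3}
\int_{\{f_1>0\}}Y(1+|\partial Z|)\le C\int_{\{f_1>0\}}(Y+\mathcal J)\le C .
\ee
An integration by parts in $z$ gives
\[
\int_{\{|z|<1\}}f_1^2=2\int\hat zf_1\bigl(\lambda_z+2yy_z+2YY_z+2XX_z\bigr).
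\]
The first three terms on the right are bounded by (\ref{r2}) and (\ref{r3}). The last is bounded by (\ref{ibp}), with $G=\hat zf_1X$, and (\ref{r3}). Hence the left-hand side is at most $C$.

We return to the original variables. Since $f_1\ge\frac18$ on $U':=U(r/20,\rho/10,\mu/10)$,
\[
\area\bigl(U'\cap\{|z|<\rho/10\}\bigr)\le M_1(\rho/10)^2,
\]
where $M_1\ge1$ depends only on $\Lambda$. Now choose $\mu=10\,T(M_1)\nu(p)$, so that $\rho=r_p/(20\,T(M_1))$. If $\ep_2$ is small, then (\ref{par}) holds, and Lemma \ref{Losc} applied to $U'$ completes the proof. \hfill$\Box$

The ball in Lemma \ref{Lsmall} shrinks as $\nu(p)/m$ grows. The point of the next proposition is that neither the radius nor the constant in its conclusion depends on this ratio.

\begin{prop}\label{Pupper}
There is a constant $C_2$, and for every $L\ge1$ there is $\delta_L=\delta_L(\Lambda)\in(0,1)$, with the following property. If $B_r(p)$ is admissible and
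\[
\nu\ge\nu(p)/L\quad\hbox{on }B_r(p),\qquad \nu(p)\le\delta_L\min\{r,1\},
\]
then $|\Phi-\Phi(p)|\le C_2\,\nu(p)$ on $B_{r/80}(p)$.
\end{prop}

\textbf{Proof.} Put $C_2=T(8)$, $m=\nu(p)/L$, $\mu=C_2\nu(p)$, $\rho=r/10$ and $U=U(\rho,\rho,\mu)$. For small $\delta_L$ we have $\mu\le\ep_1\min\{\rho,1\}$. It suffices to show that $(s,z)$ is injective on $U$. Indeed, (\ref{proj}) then gives $\area(U)\le8\rho^2$, and Lemma \ref{Losc} applies.

Let $\mathcal G=B_r(p)\cap\{N_2>\frac12\}$ and $v=\mu z-y$. On $\mathcal G$ we have $\xi(z)>\frac12$ and $\xi(v)\ge\frac\mu2+\nu$. By Lemma \ref{Lsweep}, we need only show that the section through a point $q_0\in U$ reaches $\{v=0\}$ inside $\mathcal G$. Follow it in the direction in which $|v|$ decreases, until $v=0$ or it leaves $\mathcal G$, and call this arc $\gamma$. Since $|v(q_0)|<2\mu\rho$, the length of $\gamma$ is less than $4\rho$, and
\be\label{budget}
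\gamma\subset B_{r/2}(p),\qquad \int_\gamma\nu\le2\mu\rho\le C_2Lmr .
\ee
We must show that $N_2$ does not drop to $\frac12$ on $\gamma$. Set
\[
b_1:=C_1+1,\qquad n:=\lceil4b_1C_2L/c_1\rceil,\qquad Q:=b_1^{\,n}C_2L .
\]
If $\delta_L\le\ep_2/(2Q^2)$, then Lemma \ref{Lsmall} applies to $B_{r/2}(q)$ for every $q\in\gamma$ with $\nu(q)\le Qm$. For such a point $q$, let $q'\in\gamma$ lie within distance $\ell(q):=c_1mr/(4\nu(q))$ of $q$. Then
\be\label{step}
|\Phi(q')-\Phi(q)|\le C_1\nu(q),\qquad \nu(q)/b_1\le\nu(q')\le b_1\nu(q).
\ee
The lower bound is trivial if $\nu(q')\ge\nu(q)$, and otherwise it follows from Lemma \ref{Lsmall} at $q'$.

Let $q_{i+1}$ be the point of $\gamma$ at arclength $\ell(q_i)$ after $q_i$, for as long as such a point exists. By induction, $\nu(q_i)\le b_1^{\,i}\mu\le Qm$ for $i\le n$. For these $i$, the arc from $q_i$ to $q_{i+1}$ contributes at least $c_1mr/(4b_1)$ to the integral in (\ref{budget}). Thus $q_{n+1}$ does not exist, and (\ref{step}) gives
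\[
|\Phi-\Phi(q_0)|\le b_1^{\,n+1}\mu\le\tfrac1{10}\qquad\hbox{on }\gamma,
\]
provided $\delta_L$ is small. Since $s$ is constant on $\gamma$, it follows that $|N_1|\le\frac3{10}$ and $N_3\le\frac15$ there. Hence $N_2\ge\frac9{10}$ on $\gamma$. \hfill$\Box$

\vskip0.1in
\noindent{\textbf{3.3. The Harnack inequality}}

\begin{prop}\label{PH}
There is a constant $c_3$ such that, for every admissible ball $B_R(o)$ with $R\ge\frac1{10}$,
\be\label{H}
\nu\ge c_3\,\nu(o)\qquad\hbox{on }B_{R/3}(o).
\ee
\end{prop}

\textbf{Proof.} Put $b=C_2+2$, $n=160$, $L=b^n$ and $\delta=\delta_L$. Fix an integer $l\ge1$ with $b^{-l}\le\delta/10$. For $k\ge0$ let
\[
t_k:=b^{-k}\nu(o),\qquad R_k:=\min\bigl\{R,\ \dist(o,\{\nu\le t_k\})\bigr\}.
\]
The sequence $R_k$ is nondecreasing. It equals $R$ for large $k$, since $B_R(o)$ is relatively compact. We claim that
\be\label{rec}
R_{k+n}-R_k\le80(R_k-R_{k-1})+t_k/\delta\qquad(k\ge l).
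\ee
Let $r=R_{k+n}-R_k$. We may assume that $r>t_k/\delta$. Then $R_k<R$, and there is a point $p$ with $\dist(o,p)=R_k$ and $\nu(p)=t_k$. The ball $B_r(p)$ lies in $B_{R_{k+n}}(o)$, where $\nu\ge t_{k+n}=\nu(p)/L$. Also $\nu(p)\le\delta\min\{r,1\}$. By Proposition \ref{Pupper},
\[
\nu\le(C_2+1)t_k<t_{k-1}\qquad\hbox{on }B_{r/80}(p).
\]
In particular this ball does not contain $o$, and $R_{k-1}\le R_k-r/80$. This proves (\ref{rec}).

Summing (\ref{rec}) over $k\ge l$, we find
\[
n(R-R_{l+n})\le\sum_{i=0}^{n-1}(R-R_{l+i})\le80R+2t_l/\delta\le82R .
\]
As $n=160$, this gives $R_{l+n}>R/3$. So (\ref{H}) holds with $c_3=b^{-l-n}$. \hfill$\Box$

\section{Rigidity and the radius estimate}

We now combine the Harnack inequality with Corollary \ref{Cgap}. The locally convex case of Lemma \ref{Lalt} is treated separately at the end.

\vskip0.1in
\noindent{\textbf{4.1. Proof of Theorem \ref{T2}}}

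Choose coordinates in which $\nu>0$. Suppose first that $\kappa=0$ and that $\Sigma$ is complete. Every ball is admissible, so Proposition \ref{PH} gives $\inf\nu>0$. The projection $\bar x=(x_1,x_2)$ is then a covering map, and $\Sigma$ is an entire graph of bounded slope. For large $R$ apply (\ref{gap}) to
\[
\eta=\min\bigl\{1,\ (2-\log|\bar x|/\log R)_+\bigr\}.
\]
The right-hand side tends to zero as $R\to\infty$. Hence $J\equiv0$, and $A=S=0$ by (\ref{SJ}). This proves (1).

For (2) we use the following consequence of (\ref{gap}).

\begin{lem}\label{Ldisc}
Let $\kappa=1$ and $\nu>0$. For every $Q\ge1$ there is $R(Q)$, depending only on $Q$ and $\Lambda$, with the following property. Let $B_R(p)$ be relatively compact, and let $\Pi$ be a $C^2$ map from $B_R(p)$ to a plane or a circular cylinder such that $Q^{-1}|v|\le|d\Pi(v)|\le Q|v|$ for all tangent vectors $v$. Then $R\le R(Q)$.
\end{lem}

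\textbf{Proof.} The geodesics from $\Pi(p)$ of length less than $R/Q$ lift to $B_R(p)$. This defines a local diffeomorphism $\iota$ from the Euclidean disc of radius $R/Q$ into $\Sigma$, with $\Pi\circ\iota=\exp_{\Pi(p)}$. The immersion $x\circ\iota$ is a multigraph satisfying (\ref{I}). The target of $\Pi$ is flat, so lengths in the induced metric differ from Euclidean ones by a factor of at most $Q$. On the disc take a compactly supported cutoff $\eta$ that equals $1$ on the concentric disc of half the radius and satisfies $|\nabla\eta|\le4Q^2/R$. If $R\ge8\pi Q^2/\ep_0$, then (\ref{gap}) applies. Its left-hand side is at least $\pi R^2/(4Q^4)$, and its right-hand side is at most $CQ^4$. \hfill$\Box$

Let $\kappa=1$ and put $\varrho=R(2)+1$. We claim that there is $\nu_0>0$, depending only on $\Lambda$, such that
\be\label{nu0}
\nu(p)\ge\nu_0\quad\hbox{whenever $B_{\varrho+1}(p)$ is relatively compact.}
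\ee
Proposition \ref{PH} with $R=\frac1{10}$ applies at every point of $B_{\varrho+1/2}(p)$. So the values of $\nu$ at two points of this ball at distance less than $\frac1{30}$ differ by a factor of at most $1/c_3$. Iterating along paths from $p$, we get
\[
\nu(p)/C_4\le\nu\le C_4\,\nu(p)\qquad\hbox{on }B_{\varrho+1/2}(p).
\]
Suppose that $\nu(p)$ is smaller than a suitable constant $\nu_0$. Then Proposition \ref{Pupper}, with $r=\frac1{10}$ and $L=C_4^2$, applies at every point of $B_\varrho(p)$. A second iteration gives $|\Phi-\Phi(p)|\le C\nu(p)$ on $B_\varrho(p)$. Translate so that $\Phi(p)=(0,0,\nu(p))$. If $\nu_0$ is small, then
\[
|N+(\bar x,0)|=|\Phi|\le\tfrac15\qquad\hbox{on }B_\varrho(p).
\]
Thus $\frac45\le|\bar x|\le\frac65$, and $N$ makes an angle of at most $\arcsin\frac15$ with $-(\bar x,0)$. The map $\Pi=(\bar x/|\bar x|,x_3)$ to the unit cylinder therefore satisfies the hypothesis of Lemma \ref{Ldisc} with $Q=2$. This contradicts $\varrho>R(2)$ and proves (\ref{nu0}).

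Finally, let $B_R(o)$ be relatively compact, with $R>\varrho+1$. By (\ref{nu0}), $\nu\ge\nu_0$ on $B_{R-\varrho-1}(o)$. Lemma \ref{Ldisc} with $\Pi=\bar x$ gives $R\le\varrho+1+R(1/\nu_0)$. This proves (2). \hfill$\Box$

\vskip0.1in
\noindent{\textbf{4.2. The convex case and proof of Theorem \ref{T1}}}

Choose the orientation so that $g(0)\ge0$, and then choose coordinates so that $N_3\ge0$. In case (1) of Lemma \ref{Lalt}, the theorem follows from Lemma \ref{Lclosed}, Theorem \ref{T2} and completeness.

It remains to exclude case (2). By Theorem \ref{THS}, $\Sigma$ then bounds a closed convex set $\Omega$. This set is unbounded, since $N$ is not onto. As $K>0$, the surface contains no segment, so $N$ is injective and $\int_\Sigma K\,d\Sigma\le4\pi$.

Move a point of $\Sigma$ to the origin, and let $u\ge0$ be the height over the tangent plane there. This plane meets $\Omega$ only at the origin. Hence the sets $\Omega_R=\Omega\cap\{u\le R\}$ are compact, and $\Omega$ contains a ray on which $u\to\infty$. For $t\ge1$ the slice $\Omega\cap\{u=t\}$ thus contains a translate of $\Omega\cap\{u=1\}$, and so has at least the same perimeter. By the coarea formula, $\Sigma_R=\Sigma\cap\{u<R\}$ satisfies
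\[
\area(\Sigma_R)\ge\alpha(R-1),
\]
with $\alpha>0$ independent of $R$. By convexity $\Omega_R\subset R\,\Omega_1$ for $R\ge1$. The mean curvature measure of a convex body is nonnegative, and its total mass is $2\pi$ times the mean width \cite[Sections 4.2 and 5.3]{Sch}. Therefore
\[
\int_{\Sigma_R}k_1\,d\Sigma\le2\int_{\Sigma_R}H\,d\Sigma\le\alpha'R\qquad(R\ge1),
\]
with $\alpha'$ independent of $R$. On the other hand, Lemma \ref{Lalt} gives $k_1\ge M-MK/c_M$ for every $M>0$. Hence
\[
\alpha'R\ge M\alpha(R-1)-4\pi M/c_M .
\]
For $M>\alpha'/\alpha$ this fails when $R$ is large. \hfill$\Box$

\begin{rmk}\label{R}
In case (2) of Lemma \ref{Lalt} there are no complete multigraphs, but there need not be a radius estimate. Take $g(\sigma^2)=\sigma\coth\sigma$. This equation is elliptic, $g(0)=1$, and it reads $k_2=F(k_1)$ with $F$ positive and decreasing and $kF(k)\to0$ as $k\to\infty$. For small $\ep>0$, rotate about the $z$-axis the profile $r(z)$ given by
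\[
r''=-(1+r'^2)^{3/2}F\Bigl(\frac1{r\sqrt{1+r'^2}}\Bigr),\qquad r(0)=\ep,\quad r'(0)=0 .
\]
With its inner normal, the resulting surface solves (\ref{W}). As long as $r\ge\ep/2$ and $|r'|\le1$, we have $0<-r''\le\beta:=3F(1/(2\ep))$. These bounds therefore persist for $0<z<\ell:=\sqrt{\ep/\beta}$. On this band $r'<0$, so the band is a multigraph. It contains relatively compact balls of radius $\ell/3$, and $\ell\to\infty$ as $\ep\to0$.
\end{rmk}

\end{document}
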